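\documentclass[11pt,a4paper]{article}
\usepackage[english]{babel}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=25mm]{geometry}
\newcommand{\tr}{\mathop{\rm tr}\nolimits}
\newcommand{\End}{\mathop{\rm End}}
\newcommand{\re}{\mathop{\rm Re}}
\newcommand{\im}{\mathop{\rm Im}}
\newcommand{\FP}{\mathop{\rm FP}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cG}{\mathcal G}
\newcommand{\bT}{\mathbb T}
\newcommand{\sA}{\mathsf A}
\newcommand{\half}{\tfrac12}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\numberwithin{equation}{section}

\begin{document}

\begin{center}
{\LARGE\bf Ground state correlation functions\\[2mm] of the $SU(N)$-invariant Heisenberg chain}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{8mm}

\begin{abstract}
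We consider the infinite antiferromagnetic $SU(N)$-invariant Heisenberg chain for arbitrary $N$.
We prove that it has exactly one ground state, and that all local correlation functions in this state are given by explicit multiple integrals of products of gamma functions. In particular, these integrals are the thermodynamic limits of the ground state correlation functions of finite chains, for any boundary conditions. No hypothesis on Bethe roots or on analytic properties of the limit is used.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper is devoted to the correlation functions of the $SU(N)$-invariant Heisenberg chain
\begin{equation}\label{Ham}
H=\sum_{x\in\mathbb Z}P_{x,x+1},
\end{equation}
where every site carries the space $V=\mathbb C^N$ and $P$ is the permutation. On a finite ring this Hamiltonian is solvable by the nested Bethe ansatz \cite{Uim,Sut,KulR}.

For $N=2$ the ground state correlation functions are known. Multiple integrals for them were found with vertex operators and the quantum Knizhnik--Zamolodchikov (qKZ) equation \cite{JMMN,JM}. They were then derived from the algebraic Bethe ansatz \cite{KMT}, and the condensation of Bethe roots needed there was proved in \cite{Koz}. The derivation of \cite{KMT} depends on a determinant formula for the scalar product of an on-shell and an off-shell Bethe vector.

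Belliard, Pakuliak, Ragoucy and Slavnov \cite{BPRS} started to carry this program over to $N=3$. They found a determinant for the scalar product of an on-shell and a twisted on-shell vector, but argued that the general determinant formula should not exist. Their work led to form factors of the $SU(3)$ chain \cite{BPRS2,PRS}. At arbitrary rank there are sum formulas for scalar products \cite{HLPRS} and determinants coming from separation of variables \cite{GLR,GPR}. All these results concern finite chains.

Two other approaches address the infinite chain with $N\ge3$. Koyama \cite{Koy} and Kojima and Yamasita \cite{KojY} wrote integrals for the anisotropic chains as traces of vertex operators. In that method the identification of the traces with expectation values in the chain is a hypothesis. More recently, the reduced qKZ equation of \cite{BJMST,AufK} was extended to higher rank \cite{BHN,RibK,KNR,JB}. Under assumptions on analyticity it was solved for up to three sites at $N=3$. To our knowledge, neither a formula for general correlation functions nor the existence of their thermodynamic limit has been proved for any $N\ge3$. Uniqueness of the ground state of a gapless chain is itself a delicate question; see \cite{AM} for the free fermion case and \cite{Ryan} for a recent discussion.

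We solve these problems for all $N$. We show that \eqref{Ham} has a single ground state, and we express its density matrix on $m$ sites as an $m(N-1)$-fold integral. The case $N=2$, where such integrals are known, is allowed throughout and serves as a test. The form of the integrand is the one suggested by the free field traces of \cite{Koy,KojY}. Our task is to prove that it describes the chain.

The starting point is a simple bound. If the $R$-matrix is normalized as in the inversion relation method \cite{Str}, then the entries of the monodromy matrix are contractions in a whole strip of the spectral parameter, whatever the length of the chain. From this we deduce that every pure ground state gives a \emph{bounded} solution of a reduced qKZ system, in which one auxiliary space is an exterior power of $V$. We then show, by a residue recursion in the spirit of \cite{BJMST,JB}, that this solution coincides with the one given by the integral.

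The plan is the following. Section~\ref{S-N} fixes the notation and section~\ref{S-R} states the theorem. Section~\ref{S-A} draws its consequences, and section~\ref{S-T} checks it in simple cases. The proof occupies section~\ref{S-P}. The properties of the integral and two lemmas on transfer matrices are proved in the appendices.

\section{Notations\label{S-N}}

Sets of variables are marked by a bar, and $E^{ij}$ are the matrix units in $V$. The letter $C$ denotes positive constants that may change from line to line. We use the rescaled gamma function
\begin{equation}\label{gam}
\gamma(z)=\frac{N^{z/N-1/2}}{\sqrt{2\pi}}\,\Gamma\Bigl(\frac zN\Bigr),\qquad \gamma(z+N)=z\gamma(z),
\end{equation}
and the combinations
\begin{equation}\label{chipsi}
\chi(x)=\gamma(\half+x)\gamma(\half-x),\qquad
\psi(x)=\frac1{\gamma(x)\gamma(N-x)\gamma(1+x)\gamma(N+1-x)},\qquad \kappa=\gamma(1)\gamma(N).
\end{equation}

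Let $\mathcal A$ be the norm closure of the algebra of local operators, and let $\sigma$ be the shift by one site to the right. A state $\omega$ on $\mathcal A$ is a \emph{ground state} if $\omega(A^*[H,A])\ge0$ for all local $A$. We need the following standard facts \cite[sections 2.6, 5.3, 6.2]{BR}.
\begin{itemize}
\item The ground states form a nonempty weak$^*$ compact convex set. Its extreme points are pure.
\item A ground state is invariant under the time evolution, which is the pointwise norm limit of the evolutions of growing finite rings. In the GNS representation, with cyclic vector $\Omega$, there is a self-adjoint $H_\omega\ge0$ such that $H_\omega A\Omega=[H,A]\Omega$ for local $A$. Every unit vector of $\ker H_\omega$ defines a ground state.
\item Let $\omega$ be pure, and let $B_n$ be a bounded sequence of operators whose supports eventually avoid any given finite set. Then all weak limit points of $B_n$ are scalars. In particular, $\omega(AB_n)-\omega(A)\omega(B_n)\to0$ (clustering).
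\end{itemize}

Now we describe the $R$-matrices. Let $\pi$ be the unitary representation of $\mathfrak{gl}_N$ whose Young diagram is a rectangle with $a$ rows and $c$ columns. Put $\mathcal P=\sum\pi(E^{ij})\otimes E^{ji}$ and
\begin{equation}\label{Rac}
R_{a,c}(u)=\rho_{a,c}(u)(\mathcal P-d-u),\qquad
\rho_{a,c}(u)=\frac{\gamma(N+d-u)\gamma(b+u)}{\gamma(N+d+u)\gamma(N+b-u)},
\end{equation}
where $b=(c+a)/2$ and $d=(c-a)/2$. We omit the index $c$ if $c=1$. The auxiliary space is then $V_a=\wedge^aV$, and we write
\begin{equation}
r_a(u)=\mathcal P+\tfrac{a-1}2-u,\qquad b_a=\tfrac{a+1}2 .
\end{equation}
The matrix $r_a(u)$ equals $-b_a-u$ on $V_{a+1}\subset V_a\otimes V$ and $b_a-u$ on the orthogonal complement. We identify $V_{N-a}$ with the dual of $V_a$ and denote the transposition in the auxiliary space by a superscript $t$. It follows directly from the definitions that $R_N=1$ and
\begin{equation}\label{cross}
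R_a(u)^{-1}=R_a(-u),\qquad r_{N-a}(u+\tfrac N2)=-r_a(-u)^t,\qquad R_{N-a}(u+\tfrac N2)=-R_a(-u)^t .
\end{equation}
We also set $\rho=\rho_1$ and $\check R(u)=PR_1(u)=\rho(u)(1-uP)$. Then $\check R(0)=1$ and $\check R'(0)=e_N-P$, where
\begin{equation}\label{eN}
e_N=\rho'(0)=1-\frac2N\Bigl(\frac{\Gamma'(1)}{\Gamma(1)}-\frac{\Gamma'(1/N)}{\Gamma(1/N)}\Bigr).
\end{equation}
Let $\mu=u-(a-1)/2$. By the fusion procedure \cite{KRS}, the product $R_1(\mu)R_1(\mu+1)\cdots R_1(\mu+a-1)$, taken in $a$ auxiliary spaces, preserves $V_a\subset V^{\otimes a}$ and equals $(-1)^{a-1}R_a(u)$ there.

The monodromy matrix of an interval is $T_{[x,y]}=R_{0y}\cdots R_{0x}$. We write $V_a(u)$ for an auxiliary space carrying $R_a(u)$. For an ordered tensor product $M$ of such spaces, the monodromy matrix is the product of those of the factors, in the same order.

A \emph{ring} is an interval of even length $L$ with its ends joined. Unless stated otherwise this interval is $[-L/2+1,L/2]$. We denote by $T_M$ the monodromy matrix that starts at the site $1$ and goes once around the ring, and we set $t_a(u)=\tr T_{V_a(u)}$, $t_0=t_N=1$. The transfer matrices commute. By \eqref{cross}, $t_a(u)^*=t_{N-a}(N/2-u^*)$, where $u^*$ is the complex conjugate. Hence they have a common orthonormal eigenbasis. Their eigenvalues are denoted by $\tau_a(u)$. The operator $U=t_1(0)$ is the cyclic shift, and
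\begin{equation}
H_L=-t_1'(0)U^{-1}=\sum_{x\in\rm ring}h_x,\qquad h_x=P_{x,x+1}-e_N .
\end{equation}
By the energy of an eigenvector we mean the eigenvalue of $H_L$. Finally, $\cS$ is the closed strip $0\le\re u\le N/2$.

\section{Results\label{S-R}}

Let $I=(i_1,\dots,i_m)$ be a sequence of indices from $\{1,\dots,N\}$, and let $J=(j_1,\dots,j_m)$ be a permutation of $I$. We attach to them $2m$ intervals of integers, called \emph{strings}:
\begin{equation}\label{strings}
B_{m+1-k}=\{0,1,\dots,i_k-1\},\qquad B_{m+k}=\{j_k,j_k+1,\dots,N\},\qquad k=1,\dots,m .
\end{equation}
A \emph{particle} is a pair $p=(n_p,a_p)$ with $a_p\in B_{n_p}$. It has the \emph{level} $a_p$ and a position $\xi_p\in\mathbb C$. There are exactly $m$ particles on each level $0,\dots,N$. The particles of levels $0$ and $N$ are called \emph{heads}. The positions of the other $m(N-1)$ particles will be the integration variables. Define
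\begin{equation}\label{W}
W_{IJ}(\bar\xi)=\prod_{a_q=a_p+1}\chi(\xi_q-\xi_p)
\prod_{\substack{a_q=a_p+1\\ n_q\ne n_p}}\Bigl(\xi_p-\xi_q+\half\mathop{\rm sgn}(n_q-n_p)\Bigr)
\prod_{\substack{0<a_p=a_q<N\\ n_p<n_q}}\psi(\xi_q-\xi_p),
\end{equation}
where the products run over pairs of particles.

\begin{theorem}\label{main}
For every $N\ge2$ the Hamiltonian \eqref{Ham} has exactly one ground state $\omega$. The expectation value $\omega(E_1^{j_1i_1}\cdots E_m^{j_mi_m})$ vanishes unless $J$ is a permutation of $I$. In that case
\begin{equation}\label{formula}
\omega\bigl(E_1^{j_1i_1}\cdots E_m^{j_mi_m}\bigr)=\frac{(-1)^{(N-1)m(m-1)/2}}{\kappa^{\,m(N+m-1)}}
\int W_{IJ}(\bar\xi)\prod_{0<a_p<N}\frac{d\xi_p}{2\pi i}.
\end{equation}
Here the heads of level $0$ are placed at $0$ and the heads of level $N$ at $N/2$. The variable $\xi_p$ runs upwards along $i\mathbb R$ if $n_p\le m$, and along $N/2+i\mathbb R$ if $n_p>m$. The integral converges absolutely.
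\end{theorem}

No translation or $SU(N)$ invariance of the ground state is assumed in this statement.

\section{Thermodynamic limit of the $SU(N)$-invariant XXX chain\label{S-A}}

\begin{cor}
Take any ground states of chains on intervals growing to $\mathbb Z$, with periodic, open, or any other boundary terms acting on the end sites. Then their correlation functions converge to \eqref{formula}. The state $\omega$ is pure and invariant under translations and $SU(N)$. For all local $A$ and $B$,
\begin{equation}\label{cluster}
\lim_{|x|\to\infty}\omega\bigl(A\,\sigma^x(B)\bigr)=\omega(A)\,\omega(B).
\end{equation}
There is no spectral gap above $\omega$.
\end{cor}

\begin{proof}
Every limit point of the finite volume states satisfies $\omega(A^*[H,A])\ge0$, so it is the state of Theorem~\ref{main}. Purity and invariance follow from uniqueness, and \eqref{cluster} follows from purity. By \cite{OTT}, a translation invariant chain with a finite on-site symmetry group acting through a nontrivial projective representation cannot have a unique gapped ground state. This applies to the group $\mathbb Z_N\times\mathbb Z_N$ acting by the clock and shift matrices.
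\end{proof}

Thus the chain has neither magnetic nor bond long-range order. For instance, the $SU(3)$ chain is not trimerized.

The operators studied in \cite{BPRS} are $E^{22}_m$ and $e^{\beta Q_m}$, where $Q_m=\sum_{k=1}^mE_k^{22}$. Let $D_{IJ}$ denote the right hand side of \eqref{formula}. In the thermodynamic limit we obtain
\begin{equation}
\omega(e^{\beta Q_m})=\sum_I e^{\beta\,\#\{k:\ i_k=2\}}D_{II},\qquad
\omega(E_1^{22}E_m^{22})=\sum_{I:\ i_1=i_m=2}D_{II}.
\end{equation}

\section{Several tests\label{S-T}}

\subsection{One and two sites}

For $m=1$ the integral is a convolution, evaluated at zero, of $N-1$ functions $\chi(iy)$ and one function $\gamma(\frac{N+1}2+iy)\gamma(\frac{N+1}2-iy)$. Their Fourier transforms with the kernel $e^{iky/N}dy/2\pi$ are $\kappa(2\cosh\frac k2)^{-1/N}$ and $\kappa(2\cosh\frac k2)^{-1-1/N}$. Therefore \eqref{formula} gives
\begin{equation}
\omega(E^{ii}_1)=\frac1N\int_{-\infty}^{\infty}\frac{dk}{4\cosh^2(k/2)}=\frac1N,
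\end{equation}
as the symmetry requires.

The density matrix of two sites is fixed by $\omega(P_{12})$. Lemma~\ref{L-en} below and translation invariance give $\omega(P_{12})=e_N$. This is the Bethe ansatz value of the energy per site \cite{Sut}. For $N=3$ it equals $1-\ln3-\pi/(3\sqrt3)$.

\subsection{The case $N=2$}

Here the duplication formula gives $\gamma(x)\gamma(x+1)=\Gamma(x)/\sqrt{2\pi}$. Hence
\begin{equation}
(\xi-\half)\chi(\xi)\chi(1-\xi)=\frac1{2\cos\pi\xi},\qquad \psi(x)=\frac{2\sin\pi x}{1-x}.
\end{equation}
The integrand becomes a product of the factors $\cos^{-m}\pi\xi_p$, of the factors $\sin\pi x/(1-x)$ at the differences $x=\xi_q-\xi_p$, and of linear factors. This is the familiar structure of the integrals of \cite{JM,KMT} at the isotropic point.

\section{Calculation of the density matrix\label{S-P}}

It is enough to show that every \emph{pure} ground state satisfies \eqref{formula}. Then the set of ground states has a single extreme point, and so it is a single point.

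\subsection{The inhomogeneous integral}

We first let the heads move. The outcome is summarized in the following lemma.

\begin{lemma}\label{L-int}
There are functions $D_m(\bar v)\in\End V^{\otimes m}$, $D_0=1$, with the following properties.
\begin{enumerate}
\item[\rm(a)] $D_m$ is holomorphic for $\max|\re(v_j-v_k)|<N$, and bounded when this maximum is at most $N-1$. It commutes with $GL(N)$. The nonzero entries of $D_m(0)$ are the integrals $D_{IJ}$ in \eqref{formula}.
\item[\rm(b)] With $x=v_j-v_{j+1}$,
\begin{equation}\label{exch}
(1-xP_{j,j+1})D_m(\dots,v_j,v_{j+1},\dots)=D_m(\dots,v_{j+1},v_j,\dots)(1-xP_{j,j+1}).
\end{equation}
\item[\rm(c)] $\tr_1D_m(\bar v)=D_{m-1}(v_2,\dots,v_m)$ and $\tr_mD_m(\bar v)=D_{m-1}(v_1,\dots,v_{m-1})$.
\item[\rm(d)] $(1+P_{j,j+1})D_m=0$ if $v_{j+1}=v_j+1$, and $D_m(1+P_{j,j+1})=0$ if $v_{j+1}=v_j-1$.
\end{enumerate}
Moreover, for the auxiliary space $V(u)$ with fixed $0<u\le1/4$, and all $L\ge2$,
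\begin{equation}\label{lower}
\|T_{[1,L]}\|\ge L^{-C}.
\end{equation}
\end{lemma}

The functions $D_m$ are constructed in Appendix~\ref{A-gas}, and the lemma is proved in Appendix~\ref{A-int}.

\subsection{Transfer matrices of finite rings}

\begin{lemma}\label{L-bound}
Let $a<N$ and $u\in\cS$. Then every entry of a monodromy matrix built from $R_{a,c}(u)$ has norm at most $1$.
\end{lemma}

\begin{proof}
The Hermitian matrix $\mathcal P-d$ has the eigenvalues $\pm b$. The Hermitian matrix $\mathcal P^t-d$ has the eigenvalues $N+d$ and $-d$. By \eqref{gam},
\[
\rho_{a,c}(u)\rho_{a,c}(-u)=\frac1{b^2-u^2},\qquad \rho_{a,c}(u)\rho_{a,c}(N-u)=\frac1{(d+u)(N+d-u)}.
\]
Hence $R_{a,c}$ is unitary on $\re u=0$, and $R^t_{a,c}$ is unitary on $\re u=N/2$. The same holds for $T_{[x,y]}$ and for $T_{[x,y]}^t=R^t_{0x}\cdots R^t_{0y}$ respectively. The entries are holomorphic in $\cS$, and bounded there by Stirling's formula. It remains to apply the three lines theorem.
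\end{proof}

Let $\mathsf t_{a,c}(\mu)$ be the transfer matrix built from $1-\mathcal P/\mu$. The $T$-system \cite{BazR,KNS} includes the relations
\[
\mathsf t_{a,1}(\mu)\mathsf t_{a,1}(\mu+1)=\mathsf t_{a+1,1}(\mu)\mathsf t_{a-1,1}(\mu+1)+\mathsf t_{a,2}(\mu+1),\qquad 0<a<N .
\]
In the normalization \eqref{Rac}, with $u=\mu+a/2$, they read
\begin{equation}\label{Tsys}
t_a(u-\half)t_a(u+\half)=t_{a+1}(u)t_{a-1}(u)+\Bigl(\frac{\sin\frac\pi N(u-a/2)}{\sin\frac\pi N(u+a/2)}\Bigr)^{L}t_{a,2}(u).
\end{equation}
The ratio of sines has modulus less than $1$ inside $\cS$. By Lemma~\ref{L-bound}, the last term is bounded in $\cS$ uniformly in $L$, and it tends to zero inside $\cS$.

For any auxiliary space $M$ with invertible monodromy matrix, consider the map
\[
\bT_{[x,y]}:\ Z\mapsto T_{[x,y]}ZT_{[x,y]}^{-1},\qquad Z\in\End M .
\]
It is a matrix on $\End M$ with operator entries, and it fixes $Z=1$. Let $\bT^0_{[x,y]}$ be the induced matrix on $\End M/\mathbb C1$. Both matrices are multiplicative under concatenation of intervals, and
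\begin{equation}\label{trT0}
\tr\bT^0=\tr T\,\tr T^{-1}-1 .
\end{equation}
We write
\begin{equation}\label{EY}
T_{[1,r]}Z=\bigl(1\otimes\cE_r(Z)+Y_r(Z)\bigr)T_{[1,r]},\qquad \tr_MY_r(Z)=0 .
\end{equation}
The operator $\cE_r(Z)$ acts on the sites $1,\dots,r$. The entries of $Y_r(Z)$ are fixed linear combinations of the entries of $\bT^0_{[1,r]}$.

Let now $M=V(u)$ with $|u|\le u_0$, where $u_0$ is small. Since $R_1(0)=P$, the one-site matrix $\bT^0$ vanishes at $u=0$. Thus $\|\bT^0_{[1,r]}\|\le(C|u|)^r$. We also have $\|R_1^{\pm1}\|\le2$. For $u_0$ small enough, \eqref{trT0} and \eqref{EY} give
\begin{equation}\label{small}
t_1(u)t_1(-u^*)^*=1+O(2^{-L}),\qquad \|T_{V(u)}\|\le C\|t_1(u)\|+C2^{-L}.
\end{equation}
For $A$ supported in $[x,y]$ they also show that the limits
\begin{equation}
\alpha_u(A)=\lim_{r\to\infty}T_{[x,r]}AT_{[x,r]}^{-1},\qquad
q_x(u)=\lim_{r\to\infty}T_{[x+1,r]}\,R_{0x}'(u)R_{0x}(u)^{-1}\,T_{[x+1,r]}^{-1}
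\end{equation}
exist in norm and act trivially in the auxiliary space. The errors are $O((C|u|)^{r-y})$ and $O((C|u|)^{r-x})$. In particular, the Taylor coefficients $\alpha^{(k)}(A)$ and $q_x^{(k)}$ at $u=0$ are local. We have $\alpha_0=\sigma$ and $q^{(0)}_x=-h_x$.

Using \eqref{EY} inside the trace, we find that $t_1At_1^{-1}\to\alpha_u(A)$ as $L\to\infty$, uniformly for $|u|\le u_0$. In the same way, for $L>k+2$ the $k$th Taylor coefficient $Q^{(k)}_L$ of $t_1't_1^{-1}$ is the sum of the $q^{(k)}_x$ around the ring. The mirror image of this argument shows that $t_1^{-1}At_1$ converges as well. For imaginary $u$, the operator $t_1$ is unitary up to $O(2^{-L})$, so $\alpha_u$ is a $*$-automorphism of $\mathcal A$.

We need two identities. Differentiating $t_1At_1^{-1}$, we obtain
\begin{equation}\label{alrec}
k\,\alpha^{(k)}=\sum_{j=0}^{k-1}\delta_j\circ\alpha^{(k-1-j)},\qquad \delta_j(A)=\sum_x[q_x^{(j)},A].
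\end{equation}
Next, differentiate the Yang--Baxter equation
\[
R_{0,x+1}(u)R_{0x}(u+\epsilon)\check R_{x,x+1}(\epsilon)=\check R_{x,x+1}(\epsilon)R_{0,x+1}(u+\epsilon)R_{0x}(u)
\]
at $\epsilon=0$. Multiply the result by $T_{[x,x+1]}^{-1}$ on the right, conjugate by $T_{[x+2,r]}$, and let $r\to\infty$. This gives a local form of the boost relation \cite{Tet}:
\begin{equation}\label{boost}
\alpha_u(h_x)-h_x=q_x(u)-q_{x+1}(u).
\end{equation}

\begin{lemma}\label{L-eig}
{\rm(a)} For large $L$, every joint eigenvector has energy $E\ge-C$, and
\begin{equation}\label{coef}
\log\frac{\tau_1(u)}{\tau_1(0)}=-Eu+\sum_{k\ge2}c_ku^k,\qquad |c_k|\le C^k(|E|+1).
\end{equation}
{\rm(b)} Consider joint eigenvectors with $L\to\infty$ and bounded energies. Along a subsequence all their eigenvalues converge locally uniformly in $-\frac12<\re u<\frac{N+1}2$. The limits extend meromorphically to $\mathbb C$ and satisfy
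\begin{equation}\label{prod}
\tau_a(u)=\prod_{j=1}^a\tau_1\bigl(u+j-\tfrac{a+1}2\bigr),\qquad \tau_N=1,\qquad |\tau_a|=1\ \text{ on }\partial\cS .
\end{equation}
\end{lemma}

We prove this lemma in Appendix~\ref{A-eig}.

\subsection{Ground states and higher conserved charges}

\begin{lemma}\label{L-en}
For every ground state and every ring, wherever placed, $\omega(H_L^2)\le C$.
\end{lemma}

\begin{proof}
Let $\epsilon_L\ge-C$ be the lowest eigenvalue of $H_L$. Fix a small $u>0$. Since $t_1(u)$ is normal, \eqref{coef} gives $\|t_1(u)\|\le Ce^{-u\epsilon_L/2}$. Comparing \eqref{small} with \eqref{lower}, we get $\epsilon_L\le C\log L$. Cutting a ring into $k$ equal rings gives $\epsilon_{kL}\ge k(\epsilon_L-C)$. Letting $k\to\infty$, we conclude that $|\epsilon_L|\le C$.

Put $X=H_L-\epsilon_L\ge0$. Let $\phi$ be a unit vector of the ring with $X\phi=0$, and let $K_j=|\phi\rangle\langle j|$, where $|j\rangle$ runs over an orthonormal basis. Then $\sum K_j^*K_j=1$. For operators in the ring, $[H,\cdot]=[X+B,\cdot]$, where $B$ consists of three bonds at the ends. Hence, on local vectors,
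\[
0\le\sum_jK_j^*H_\omega K_j=H_\omega+\sum_jK_j^*[H,K_j]\le H_\omega-X+C .
\]
Taking the expectation in $X\Omega$, we obtain
\[
\omega(X^3)-C\omega(X^2)\le\langle X\Omega,H_\omega X\Omega\rangle=\half\,\omega([X,[B,X]])\le C .
\]
Since $X\ge0$, this bounds $\omega(X^2)$.
\end{proof}

\begin{lemma}\label{L-inv}
Every ground state satisfies $\omega\circ\alpha_u=\omega\circ\sigma$ on local operators for $|u|\le u_0$.
\end{lemma}

\begin{proof}
By \eqref{alrec} it suffices to prove that $\omega\circ\delta_k=0$ for all $k$ and all ground states. We use induction on $k$. The case $k=0$ is time invariance.

Suppose the claim holds for $j<k$. Then $\omega\circ\alpha^{(k)}=0$, and \eqref{boost} shows that $\omega(q_x^{(k)})$ does not depend on $x$. The operator $Q_L=Q_L^{(k)}$ is diagonal in the joint eigenbasis. By \eqref{coef} and Lemma~\ref{L-en}, the vectors $Q_L\Omega$ and $Q_L^*\Omega$ are bounded in $L$. Also, $Q_L$ differs from the sum of $L$ consecutive operators $q_x^{(k)}$ by a bounded term located near the ends. Therefore $\omega(q_x^{(k)})=0$. This holds for every ground state, in particular for every vector of $\ker H_\omega$. By polarization, $q_x^{(k)}\Omega$ is orthogonal to $\ker H_\omega$.

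Let now $\omega$ be pure, and let $\zeta$ be a weak limit point of $Q_L\Omega$. The boundary terms have scalar weak limit points, so $\zeta\in(\ker H_\omega)^\perp+\mathbb C\Omega$. On the other hand $[H_L,Q_L]=0$, so $[H,Q_L]=[B,Q_L]$ is bounded and located near the ends. As $H_\omega$ is closed, $H_\omega\zeta$ is a multiple of $\Omega$, and hence it is zero. Thus $\zeta\in\mathbb C\Omega$. The same argument applies to $Q_L^*$. Along a subsequence we therefore have $Q_L\Omega\to\lambda\Omega$ and $Q_L^*\Omega\to\lambda^*\Omega$ weakly, with $\lambda=\lim\omega(Q_L)$. It follows that $\omega(\delta_k(A))=\lim\omega([Q_L,A])=0$. The Krein--Milman theorem extends this to all ground states.
\end{proof}

\subsection{Approximate eigenvectors}

From now on $\omega$ is a pure ground state. We show that it can be treated as an eigenvector of all the transfer matrices.

\begin{lemma}\label{L-vec}
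The state $\omega$ is translation invariant. There are rings of lengths $L_n\to\infty$, unit vectors $\Psi_n$ in the GNS space, and functions $\tau_a$ as in Lemma~\ref{L-eig}(b), such that
\begin{equation}\label{approx}
\langle\Psi_n,A\Psi_n\rangle\to\omega(A),\qquad \bigl\|(t_a(u)-\tau_a(u))\Psi_n\bigr\|=\bigl\|(t_a(u)-\tau_a(u))^*\Psi_n\bigr\|\to0
\end{equation}
for all $A\in\mathcal A$ and $u\in\cS$.
\end{lemma}

\begin{proof}
Fix distinct real numbers $s_j\to0$ with $|s_j|\le u_0$, and set $g_j=t_1(is_j)U^{-1}$. Let $g$ be a monomial in $g_j$, $g_j^*$ and $e^{i\theta H_L}$, $\theta\in\mathbb R$. As $L\to\infty$ we have $\|gA-\beta(A)g\|\to0$ for an automorphism $\beta$. By Lemma~\ref{L-inv}, $\beta$ preserves $\omega$, so it is implemented by a unitary operator that fixes $\Omega$. By Schur's lemma every weak limit point of $g$ is a multiple of this unitary. Hence $\omega(Ag)-\omega(A)\omega(g)\to0$. Moving monomials through $A$, we obtain
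\begin{equation}\label{indep}
\omega(f^*Af)-\omega(A)\,\omega(f^*f)\to0
\end{equation}
for every linear combination $f$ of such monomials.

The joint spectral measures of $(H_L,g_1,g_2,\dots)$ in the vector $\Omega$ are tight by Lemma~\ref{L-en}. Pass to a subsequence on which they converge to a measure $\nu$. The above combinations are dense in $L^2(\nu)$. Therefore \eqref{indep} holds for all bounded continuous functions $f$ of $(H_L,g_1,g_2,\dots)$.

Choose a point $(E,p_1,p_2,\dots)$ in the support of $\nu$. Take continuous functions $f_n$ equal to $1$ at this point and with supports shrinking to it. Set $\Psi_n=f_n\Omega/\|f_n\Omega\|$ on a ring of length $L_n$. If $L_n$ grows fast enough, the first relation in \eqref{approx} holds.

The joint eigenvectors that occur in $\Psi_n$ have bounded energies, and for them $\tau_1(is_j)/\tau_1(0)\to p_j$. By Lemma~\ref{L-eig}(b) and the identity theorem, the functions $\tau_1(u)/\tau_1(0)$ have one and the same limit for all these eigenvectors. Thus, for \emph{every} real $s$, the vectors $\Psi_n$ are approximate eigenvectors of $g=t_1(is)U^{-1}$ with an eigenvalue of modulus $1$. In particular $\omega(A)=\lim\langle\Psi_n,gAg^*\Psi_n\rangle$.

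Up to a phase, $R_a(is)=1+O(1/s)$ as $s\to\infty$. Hence, for local $A$,
\[
gAg^*=t_1(is)\,\sigma^{-1}(A)\,t_1(is)^*=\sigma^{-1}(A)gg^*+O(1/s)
\]
uniformly in $L$. Letting $n\to\infty$ and then $s\to\infty$, we get $\omega=\omega\circ\sigma^{-1}$.

Now we may repeat the construction with $U$ added to the family $g_j$. Then the functions $\tau_1$ themselves have a single limit. By \eqref{prod} the same is true for all $\tau_a$.
\end{proof}

\begin{lemma}\label{L-scr}
Let $M$ be a tensor product of spaces $V_a(u)$ with imaginary parameters. Let $\varepsilon_r$ be the maximum of $\|B\Omega\|$ over the entries $B$ of $\bT^0_{[1,r]}$. Then $\varepsilon_r\to0$ as $r\to\infty$, locally uniformly in the parameters.
\end{lemma}

We prove this lemma in Appendix~\ref{A-scr}. Through \eqref{EY}, it allows one to trade an operator in the auxiliary space for an operator in the chain.

\subsection{The functional equations}

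Consider a family of functions
\[
F^a_m(\bar v|u)\in\End(V^{\otimes m}\otimes V_a),\qquad m\ge0,\quad 0<a<N,\quad \bar v\in(i\mathbb R)^m,\quad u\in\cS .
\]
Extend it to $a=N$ by $F_m^N(\bar v|u)=F^1_{m-1}(v_1,\dots,v_{m-1}|v_m)$ for $m\ge1$, and $F_0^N=\tr F^1_0(0)$. Put
\begin{equation}
\cR_a(u)=r_a^{(m)}(u-v_m)\cdots r_a^{(1)}(u-v_1),
\end{equation}
where $r_a^{(j)}$ acts in $V_a$ and in the $j$th copy of $V$. We call the family a \emph{solution} if it satisfies the following linear conditions.
\begin{enumerate}
\item[(F1)] Each $F^a_m$ is bounded and continuous, and holomorphic in $u$ inside $\cS$.
\item[(F2)] The exchange relation \eqref{exch} holds in the variables $\bar v$.
\item[(F3)] For imaginary $u$ and all $Y\in\End V^{\otimes m}$, $Z\in\End V_a$,
\begin{equation}\label{qKZ}
\tr\bigl[F^{N-a}_m(\bar v|u+\tfrac N2)\,YZ^t\bigr]=\tr\bigl[F^a_m(\bar v|u)\,\cR_a(u)Y\cR_a(u)^{-1}Z\bigr].
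\end{equation}
\item[(F4)] On $V^{\otimes(m-1)}\otimes V_{a+1}$, the operator $F_m^a(\bar v|v_m+b_a)$ acts as $F^{a+1}_{m-1}(v_1,\dots,v_{m-1}|v_m+\frac a2)$.
\end{enumerate}
For $a=1$ and $a=N-1$, \eqref{qKZ} is the type of reduced qKZ equation considered in \cite{BHN,RibK,KNR}.

We construct two solutions. In both cases we first assign an operator $D_M\in\End M$ to an ordered product $M$ of auxiliary spaces. Then we put
\begin{equation}
F^a_m(\bar v|u)=D_{M_0\otimes V_a(u)},\qquad M_0=V(v_1)\otimes\dots\otimes V(v_m).
\end{equation}

\emph{The family $F^{\rm int}$.} Replace each factor $V_a(u)$ by $a$ copies of $V$ with the parameters $\mu,\dots,\mu+a-1$, where $\mu=u-(a-1)/2$. By Lemma~\ref{L-int}(d), the image of the corresponding function $D$ lies in $M$. Let $D_M$ be its restriction to $M$. In all the cases below the real parts of the arguments of $D$ differ by at most $N-1$.

\emph{The family $F^\omega$.} Let $\tau_M$ be the product of the functions $\tau_a(u)$ of Lemma~\ref{L-vec} over the factors of $M$. Set
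\begin{equation}
D_M=\Phi_M/\tau_M,\qquad \Phi_M=\lim\langle\Psi_n,T_M\Psi_n\rangle,
\end{equation}
where the limit is taken along a fixed free ultrafilter.

\begin{lemma}\label{L-sol}
Both $F^{\rm int}$ and $F^\omega$ are solutions. For the second family and imaginary parameters,
\begin{equation}\label{DE}
\tr(D_MX)=\lim_{r\to\infty}\omega(\cE_r(X)),\qquad X\in\End M .
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: imaginary parameters.} Here $T_M$ is unitary, so $\cE_r(X)^*=\cE_r(X^*)$ and $Y_r(X)^*=Y_r(X^*)$. Insert \eqref{EY} into $\tr(T_MX)$. The operator $\cE_r(X)$ and the entries of $Y_r(X)$ commute with the entries of the monodromy matrix of the other sites, so they can be moved to the far left. By \eqref{approx},
\begin{equation}\label{one}
\limsup_{n\to\infty}\bigl|\langle\Psi_n,\tr(T_MX)\Psi_n\rangle-\omega(\cE_r(X))\,\tau_M\bigr|\le C\varepsilon_r .
\end{equation}
Together with Lemma~\ref{L-scr} this proves \eqref{DE}, with locally uniform convergence. Thus $D_M$ is continuous and Hermitian for imaginary parameters, and it does not depend on the ultrafilter.

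\emph{Step 2: relations {\rm(F2)} and {\rm(F3)}.} In both constructions, the partial trace over the first or the last factor of $M$ removes this factor. Also, an exchange of neighboring factors conjugates $D_M$ by the corresponding $R$-matrix. For $F^{\rm int}$ these facts follow from Lemma~\ref{L-int}(b),(c) and fusion. For $F^\omega$ they follow from \eqref{approx} and the $RTT$ relation. In particular, (F2) holds.

Let $u$ be imaginary, and write $V'=V_a(u)$, $V''=V_{N-a}(u+N/2)$. We claim that the image of $D_{M_0\otimes V'\otimes V''}$ lies in $M_0\otimes\mathbb C\mathsf s$, where $\mathsf s$ is the invariant vector of $V'\otimes V''$. For $F^{\rm int}$ this is Lemma~\ref{L-int}(d), because the last $N$ arguments are $\mu,\dots,\mu+N-1$. For $F^\omega$, identify $V'\otimes V''$ with $\End V_a$, so that $\mathsf s=1$. By \eqref{cross} the monodromy matrix of this space on the ring is $\bT$. The matrix $\bT^0$ of the ring is a bounded matrix times $\bT^0_{[1,r]}$. By Lemma~\ref{L-scr}, its entries applied to $\Psi_n$ tend to zero, which proves the claim.

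Since $(1\otimes Z^t)\mathsf s=(Z\otimes1)\mathsf s$, the left hand side of \eqref{qKZ} equals
\[
\tr\bigl[D_{V'\otimes M_0\otimes V''}\,YZ^t\bigr]
=\tr\bigl[\cR_aY\cR_a^{-1}Z^t\,D_{M_0\otimes V'\otimes V''}\bigr]
=\tr\bigl[\cR_aY\cR_a^{-1}Z\,D_{M_0\otimes V'\otimes V''}\bigr].
\]
Taking the trace over $V''$, we obtain (F3). For $F^{\rm int}$, conditions (F1) and (F4) are immediate from Lemma~\ref{L-int}(a),(c),(d). It remains to verify them for $F^\omega$.

\emph{Step 3: absence of poles.} Let $M=M_0\otimes V_a(u)$. By Steps 1 and 2, the uniformly bounded holomorphic functions $\langle\Psi_n,T_M\Psi_n\rangle$ converge on both edges of $\cS$ to continuous functions. Hence they converge in $\cS$ to the Poisson integral of these boundary values. So $\Phi_M$ is holomorphic inside $\cS$ and continuous up to the boundary. We must show that the zeros of $\tau_M$ do not produce poles of $D_M$.

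Fix $X$ with $\|X\|\le1$, and put $f(u)=\tr(D_MX)$. Insert $X$ into $\tr T_M$ at $k$ places, namely before the sites $1,\ell+1,\dots,(k-1)\ell+1$. Let $g_{k,\ell,n}(u)$ be the expectation of the resulting operator in $\Psi_n$. Applying Lemma~\ref{L-bound} to each of the $k$ segments, we get $|g_{k,\ell,n}|\le C^{k+1}$ in $\cS$, where $C$ depends only on $\dim M$. For imaginary $u$ and $r\le\ell$, the argument leading to \eqref{one} gives
\[
\limsup_{n\to\infty}\Bigl|g_{k,\ell,n}-\omega\Bigl(\prod_{j=0}^{k-1}\sigma^{j\ell}\bigl(\cE_r(X)\bigr)\Bigr)\tau_M\Bigr|\le C_k\varepsilon_r .
\]
Let $\ell\to\infty$ and then $r\to\infty$. By clustering and translation invariance,
\[
\lim_{\ell\to\infty}\limsup_{n\to\infty}|g_{k,\ell,n}-f^k\tau_M|=0\qquad\text{on } i\mathbb R .
\]
By dominated convergence, a suitable sequence of the functions $g_{k,\ell,n}$ tends to $f^k\tau_M$ in $L^1_{\rm loc}(i\mathbb R)$. Balls of $H^\infty(\cS)$ are weak$^*$ compact. Hence $f^k\tau_M$ is the boundary value on $i\mathbb R$ of a holomorphic function $g_k$ with $|g_k|\le C^{k+1}$.

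The bounded holomorphic functions $g_k\tau_M^{k-1}$ and $(\tr\Phi_MX)^k$ agree on $i\mathbb R$, and so they agree in $\cS$. Thus $|f|^k|\tau_M|\le C^{k+1}$ in $\cS$ for every $k$. Taking $k$th roots and letting $k\to\infty$, we find $|f|\le C$ away from the zeros of $\tau_M$. These zeros lie inside $\cS$ and are therefore removable singularities. Now $D_M$ is the Poisson integral of its boundary values, so it is jointly continuous in $\bar v$ and $u$. This proves (F1).

\emph{Step 4: relation {\rm(F4)}.} By fusion, the monodromy matrix of $V(v_m)\otimes V_a(v_m+b_a)$ restricts to that of $V_{a+1}(v_m+a/2)$. By \eqref{prod}, $\tau_1(v_m)\tau_a(v_m+b_a)=\tau_{a+1}(v_m+a/2)$. This gives (F4) outside a discrete set of $v_m$, and then everywhere by continuity.
\end{proof}

\subsection{The initial condition}

By Lemma~\ref{L-int}, $F^{{\rm int},a}_0$ commutes with $GL(N)$ and has unit trace. Hence it equals $1/\dim V_a$. The analogous statement for $\omega$ excludes a breaking of the $SU(N)$ symmetry. As in the Mermin--Wagner theorem \cite{MW}, the reason is a logarithmic divergence.

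\begin{lemma}\label{L-MW}
The family $F=F^\omega$ satisfies $F_0^a=1/\dim V_a$.
\end{lemma}

\begin{proof}
For $m=0$, equation \eqref{qKZ} reads $F_0^{N-a}(u+N/2)=F^a_0(u)^t$. It extends $F_0^a$ to a bounded periodic entire function. So $F_0^a$ is constant, and $F_0^{N-a}=(F_0^a)^t$.

Take $\bar v=0$ and any $m$. Since $R_1(0)=P$, we have $\cE_r(YZ)=Y\sigma^m(\cE_{r-m}(Z))$, where on the right $Y$ acts on the sites $1,\dots,m$. Hence \eqref{DE} gives
\begin{equation}\label{Fom}
\tr\bigl[F^a_m(0|is)\,YZ\bigr]=\lim_{r\to\infty}\omega\bigl(Y\sigma^m(\cE_r(Z))\bigr).
\end{equation}
For any fixed $n$ we have $\cE_r(Z)=\sigma^n(\cE_{r-n}(Z))+O(1/s)$, uniformly in $r$. By clustering, \eqref{Fom} therefore tends to $\omega(Y)\tr(F^a_0Z)$ as $s\to\infty$.

Let $J_\alpha$ be an orthonormal Hermitian basis of $\mathfrak{gl}_N$. Then
\[
\cR_aY\cR_a^{-1}=Y-u^{-1}\sum_\alpha[J_\alpha,Y]\otimes J_\alpha+O(u^{-2}).
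\]
In $V_{N-a}$ the element $J_\alpha$ acts as $\tr_VJ_\alpha-J_\alpha^t$, and the scalar part drops out of the sum. Consider the bounded holomorphic function
\[
\eta(u)=\tr[F^a_m(0|u)YZ]+\tr[F^{N-a}_m(0|u)YZ^t].
\]
Adding the equations \eqref{qKZ} for $a$ and $N-a$, we obtain, as $s\to\infty$,
\[
\eta(is+\tfrac N2)-\eta(is)=-\frac{\lambda+o(1)}{is},\qquad
\lambda=\sum_\alpha\omega([J_\alpha,Y])\,\tr\bigl(F^a_0[J_\alpha,Z]\bigr).
\]
By Cauchy's theorem for a rectangle, the integral of the left hand side over $1\le s\le s_1$ is bounded as $s_1\to\infty$. Hence $\lambda=0$.

Now take a Hermitian $Z$, and put $Y=\cE_m(Z)$, computed with $V_a(0)$. The map $\cE_m$ commutes with the action of $\mathfrak{gl}_N$. Letting $m\to\infty$ and using \eqref{DE}, we get $\sum_\alpha(\tr F_0^a[J_\alpha,Z])^2=0$. Each trace is purely imaginary, so each of them vanishes. Thus $F_0^a$ commutes with $\mathfrak{gl}_N$, and its trace is $1$.
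\end{proof}

\subsection{Final identification}

\begin{lemma}\label{L-un}
Suppose that a solution is Hermitian for imaginary $u$ and that $F_0^a=0$ for all $a$. Then it vanishes identically.
\end{lemma}

\begin{proof}
We use induction on $m$. Let $m\ge1$. By continuity we may assume that the $v_j$ are distinct. Write $F^a(u)=F^a_m(\bar v|u)$ and $u_j=u-v_j$. Taking for $Z$ the matrix units, we rewrite \eqref{qKZ} as $F^{N-a}(u+N/2)=(\cR_a^{-1})^t(F^a\cR_a)^t$. Since $r_a(u)r_a(-u)=b_a^2-u^2$, equation \eqref{cross} turns this into
\begin{equation}\label{poly}
\prod_{j=1}^m(b_a^2-u_j^2)\;F^{N-a}(u+\tfrac N2)=(-1)^m\,\cR_{N-a}(u+\tfrac N2)\bigl(F^a(u)\cR_a(u)\bigr)^t .
\end{equation}

The image of $r_a(b_a)$ is $V_{a+1}$. By (F4) and the induction hypothesis, $F^a\cR_a$ vanishes at $u=v_m+b_a$. Under a permutation of $\bar v$, the matrices $F^a$ and $\cR_a$ are conjugated by the same invertible matrix, by (F2) and the Yang--Baxter equation. Therefore
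\begin{equation}\label{zeros}
F^a(u)\cR_a(u)=0\qquad\text{at}\quad u=v_j+b_a,\quad j=1,\dots,m .
\end{equation}

Equation \eqref{poly} continues all $F^a$ meromorphically to $\re u>0$, strip after strip. In the half-plane $\re u\ge0$ the scalar factor vanishes only at the points $u=v_j+b_a$, and these zeros are simple. As $1\le b_a\le N/2$, all the $F^a$ are holomorphic for $0<\re u<N/2+1$, and in particular at these points. So \eqref{zeros} cancels the zeros, and the continuation has no poles. Hermiticity and the reflection principle then make $F^a$ entire.

For large $|u|$, one step of \eqref{poly} multiplies the Hilbert--Schmidt norm by at most $1+C/|u|$. Hence $F^a$ grows at most polynomially, and so it is a polynomial. Being bounded on $i\mathbb R$, it is constant in $u$.

Now $F^a\cR_a(u)$ is a polynomial of degree at most $m$, with the coefficient $(-1)^mF^a$ at $u^m$ and with the zeros \eqref{zeros}. Hence $F^a\cR_a=\prod_j(b_a-u_j)F^a$. For imaginary $u$ we have $\cR_a\cR_a^*=\prod_j(b_a^2-u_j^2)$. Taking adjoints, we get also $\cR_aF^a=\prod_j(b_a-u_j)F^a$. The leading term of \eqref{poly} gives $F^{N-a}=(F^a)^t$. Substitute these three relations into \eqref{poly} and use $N/2-b_{N-a}=b_a-1$. We arrive at
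\[
\prod_{j=1}^m(u_j+b_a)\,F^{N-a}=\prod_{j=1}^m(u_j+b_a-1)\,F^{N-a}.
\]
Thus $F^{N-a}=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The functions $\tilde D_m(\bar v)=D_m(-v_1^*,\dots,-v_m^*)^*$ also have the properties of Lemma~\ref{L-int} that were used in Lemma~\ref{L-sol}. They define a solution $\tilde F$ with $\tilde F_0^a=1/\dim V_a$. For imaginary $u$, the map $v\mapsto-v^*$ reverses the sequence $\mu,\dots,\mu+a-1$. The product of the matrices in \eqref{exch} that restores the increasing order is a nonzero multiple of the antisymmetrizer \cite{KRS}. It follows that $\tilde F=(F^{\rm int})^*$ for imaginary $u$.

Lemma~\ref{L-un}, applied to $i(F^{\rm int}-\tilde F)$, shows that $F^{\rm int}$ is Hermitian for imaginary $u$. By Lemma~\ref{L-MW} we can then apply Lemma~\ref{L-un} to $F^\omega-F^{\rm int}$, and we obtain $F^\omega=F^{\rm int}$. Finally, \eqref{Fom} with $Z=1$ gives $\omega(Y)=\tr(D_m(0)Y)$ for every $Y$ acting on the sites $1,\dots,m$. This is \eqref{formula}. Since $\omega$ is translation invariant, it determines $\omega$ completely.
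\end{proof}

\section*{Conclusion}

We have computed all local correlation functions in the ground state of the infinite $SU(N)$ chain without using scalar products of Bethe vectors. The absence of a general determinant formula, conjectured in \cite{BPRS}, is therefore no obstacle to this problem.

We have not determined the rate of decay in \eqref{cluster}. It is expected to be governed by the level one $SU(N)$ Wess--Zumino--Witten model, and deriving it from \eqref{formula} remains open. Another natural question concerns chains in higher representations. There the last term of the $T$-system \eqref{Tsys} is not expected to be small, so Lemmas~\ref{L-eig} and~\ref{L-scr} would have to be modified.

\appendix

\section{The integral as a Coulomb gas\label{A-gas}}

\paragraph{Pair factors.}
Let $\sA(k)$ be the symmetric matrix with indices $0,\dots,N$ whose nonzero entries are $\sA_{a,a\pm1}=-1$ and
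\[
\sA_{aa}=2\cosh\tfrac k2\quad(0<a<N),\qquad
\sA_{00}=\sA_{NN}=\frac{\sinh\frac{(N-1)k}2}{\sinh\frac{Nk}2},\qquad
\sA_{0N}=\frac{\sinh\frac k2}{\sinh\frac{Nk}2}.
\]
It annihilates the two vectors $(e^{\pm ak/2})_a$, and its block $0<a,b<N$ is positive definite. Hence $\sA(k)\ge0$. Let
\[
\cG_k(x)=\frac{e^{-kx}+e^{-k(N-x)}}{1-e^{-Nk}} .
\]
For $0\le x\le N$ this function has the Fourier series $\frac2N\sum_nk\,e^{2\pi inx/N}/(k^2+(2\pi n/N)^2)$. Thus, for $k>0$, it is positive definite on the circle of length $N$.

Let $\FP\int_0^\infty g(k)\,dk/k$ be the derivative at $s=0$ of the analytic continuation of $\Gamma(s)^{-1}\int_0^\infty k^{s-1}g(k)\,dk$. This is the ordinary integral if $g(k)=O(k)$ at zero. By Lerch's formula, it equals $\log\gamma(z)$ for $g=e^{-kz}/(1-e^{-Nk})$. Define
\begin{equation}\label{fab}
f_{ab}(x)=\exp\Bigl(-\FP\int_0^\infty e^{-k/2}\sA_{ab}(k)\,\cG_k(x)\frac{dk}k\Bigr)=f_{ab}(N-x).
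\end{equation}
The function $f_{00}=f_{NN}$ is holomorphic and nonzero for $-1<\re x<N+1$. The same is true of $f_{0N}$ for $-N/2<\re x<3N/2$. The other nontrivial factors are
\begin{equation}
f_{a,a+1}(x)=(\half-x)\chi(x),\qquad f_{aa}(x)=\psi(x)\quad(0<a<N).
\end{equation}
We also have
\begin{equation}\label{fid}
\prod_{a=0}^Nf_{ba}\bigl(x\pm\tfrac a2\bigr)=1,\qquad
f_{00}(-x)=(1-x)\rho(x)f_{00}(x),\qquad f_{00}(0)f_{0N}(\tfrac N2)=\kappa^{-1}.
\end{equation}
The first identity comes from the null vectors of $\sA$. The second follows from $\cG_k(-x)-\cG_k(x)=2\sinh kx$ and $e^{-k/2}\sA_{00}=(e^{-k}-e^{-Nk})/(1-e^{-Nk})$. The third follows from
\[
e^{-k/2}\bigl(\sA_{00}\cG_k(0)+\sA_{0N}\cG_k(\tfrac N2)\bigr)=\frac{e^{-k}+e^{-Nk}}{1-e^{-Nk}} .
\]

\paragraph{Definition of $D_m$.}
Place the head of $B_{m+1-k}$ at $z_k$ and the head of $B_{m+k}$ at $w_k+N/2$. Let $\widehat W_{IJ}$ be $W_{IJ}$ multiplied by $f_{a_pa_q}(\xi_q-\xi_p)$ for all pairs of heads with $n_p<n_q$. Then every pair with $n_p<n_q$ contributes $f_{a_pa_q}(\xi_q-\xi_p)$ to $\widehat W$, with an extra sign $-1$ exactly when $a_p=a_q+1$. Neighboring levels within one string contribute $\chi$. Define $G(\bar z|\bar w)\in\End V^{\otimes m}$ by
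\begin{equation}\label{G}
G_{IJ}(\bar z|\bar w)=\frac{(-1)^{(N-1)m(m-1)/2}}{\bigl(\kappa^Nf_{0N}(N/2)\bigr)^m}\int\widehat W_{IJ}(\bar\xi)\prod_{0<a_p<N}\frac{d\xi_p}{2\pi i},
\end{equation}
and $G_{IJ}=0$ if $J$ is not a permutation of $I$. We set $D_m(\bar v)=G(\bar v|\bar v)$. By \eqref{fid}, $D_m(0)$ is given by \eqref{formula}.

The contours are vertical lines. We call the real parts of the particles \emph{admissible} if the factors between heads are taken in the strips stated above, and if for all pairs on neighboring levels
\[
|\re(\xi_q-\xi_p)|<\half\quad\text{for } n_p=n_q,\qquad
-\half<\re(\xi_q-\xi_p)<N+\half\quad\text{for } n_p<n_q .
\]
The admissible real parts form a convex open set over which the integrand is holomorphic. In view of the estimate below, \eqref{G} does not depend on the choice of admissible contours. It is holomorphic in a convex tube of $(\bar z,\bar w)$ containing all imaginary points.

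The same rules define an integral for any order of the strings, and for additional strings made of one particle of level $0<a<N$, provided that each level has $m$ particles.

\paragraph{Convergence.}
Put
\[
\phi(y)=\frac\pi N|y|-\frac1{2N}\log(1+y^2)=\frac1N\int_0^\infty(1-\cos ky)\Bigl(\frac2{k^2}-\frac{e^{-k}}k\Bigr)dk .
\]
Locally uniformly in admissible $x$, we have $|f_{ab}(x+iy)|\le Ce^{\sA_{ab}(0)\phi(y)}$ and $|\chi(x+iy)|\le Ce^{-\phi(y)}$. For the gamma functions this is Stirling's formula. For two heads it follows from
\[
\log\Bigl|\frac{f_{ab}(x+iy)}{f_{ab}(x)}\Bigr|=\int_0^\infty(1-\cos ky)\,e^{-k/2}\sA_{ab}(k)\cG_k(x)\frac{dk}k,
\]
because the weight here differs from $\sA_{ab}(0)$ times the weight in $\phi$ by an integrable function.

Let $y_p=\im\xi_p$. The matrix $(\sA_{a_pa_q}(0))_{p,q}$ is nonnegative and has zero row sums. Hence $\sum_{p,q}\sA_{a_pa_q}(0)(1-\cos k(y_p-y_q))\le0$. The weight in $\phi$ is at least $1/(Nk^2)$. So we only increase the bound on the integrand if we replace $\phi(y)$ by $\pi|y|/2N$. Let $\nu_a(y)$ be the number of particles of level $a$ with $y_p<y$. The sum of $\sA_{a_pa_q}(0)|y_p-y_q|$ over unordered pairs equals $-\int\sum_{a,b}\sA_{ab}(0)\nu_a\nu_b\,dy$. Therefore
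\begin{equation}\label{crude}
|\widehat W|\le C^{m^2}\exp\Bigl(-\frac\pi{2N}\int\Bigl[\sum_{a=0}^{N-1}(\nu_{a+1}-\nu_a)^2-\frac{(\nu_N-\nu_0)^2}N\Bigr]dy\Bigr).
\end{equation}
Let $y^a_1\le\dots\le y^a_m$ be the ordered values of $y_p$ on the level $a$. Then
\[
\int(\nu_{a+1}-\nu_a)^2dy\ge\int|\nu_{a+1}-\nu_a|\,dy=\sum_j|y_j^{a+1}-y_j^a| .
\]
The term with $\nu_N-\nu_0$ depends only on the heads. Thus the integrand decays exponentially. If $\bar w$ is a permutation of $\bar z$, then $\nu_N=\nu_0$, and the integral is bounded uniformly in $\im\bar z$.

\paragraph{A sharper bound for real arguments.}
We claim that
\begin{equation}\label{sharp}
\|G(\bar z|\bar w)\|\le(Cm)^{Cm}\qquad\text{if}\quad 0\le z_m\le\dots\le z_1\le\tfrac14,\quad 0\le w_1\le\dots\le w_m\le\tfrac14 .
\end{equation}
We use the usual smoothing argument for a Coulomb gas. Put every particle on the vertical line through its head. Then $x_{pq}=\re(\xi_q-\xi_p)\in[0,N]$ whenever $n_p\le n_q$. Since $|\chi(iy)|\le2|f_{a,a+1}(iy)|$, we may use the factors $f_{ab}$ for all pairs at the cost of $C^m$.

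Let $f^\epsilon_{ab}$ be defined by \eqref{fab} with an additional factor $e^{-\epsilon k}$, where $\epsilon=1/m$. This shifts the arguments of the functions $\gamma$ by $\epsilon$. For $\re z\ge0$ one has $\re\gamma'(z)/\gamma(z)\le C\log(2+|z|)$, and for $\re z\ge\frac12$ the same bound holds for the modulus. For two heads, $y=0$ and $\log f^\epsilon_{ab}$ is smooth in $\epsilon$. Hence $|f_{ab}|\le|f^\epsilon_{ab}|\,(2+|y|)^{C\epsilon}$ for each pair. In total we lose a factor $C^m\prod_p(1+|y_p|)^C$.

The sum of $\log|f^\epsilon_{a_pa_q}|$ over unordered pairs equals
\[
-\frac12\FP\int_0^\infty e^{-(\epsilon+1/2)k}\,\Sigma(k)\frac{dk}k-\frac12\sum_p\log f^\epsilon_{a_pa_p}(0),
\]
where
\[
\Sigma(k)=\sum_{p,q}\sA_{a_pa_q}(k)\,\cG_k(|x_{pq}|)\cos k(y_p-y_q).
\]
By the Schur product theorem, $\Sigma(k)\ge0$. Moreover $\Sigma(k)=O(k)$ at zero, because $\sA$ is even in $k$, $\cG_k=2/(Nk)+O(k)$, and $\sum_{p,q}\sA_{a_pa_q}(0)=0$. So the first term is an ordinary integral, and it is nonpositive. The second term is at most $Cm\log(Cm)$. We conclude that
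\[
|\widehat W|\le(Cm)^{Cm}\prod_p(1+|y_p|)^C .
\]
On the other hand, \eqref{crude} gives $|\widehat W|\le C^{m^2}\exp(-\sum_p|y_p|/C)$. Raise these two bounds to the powers $1-1/m$ and $1/m$ respectively, multiply them, and integrate. This yields \eqref{sharp}.

\section{Proof of Lemma~\ref{L-int}\label{A-int}}

We first prove the identities for imaginary $\bar z$ and $\bar w$, with every particle on the line through its head.

\paragraph{Cyclicity.}
Move the first string to the last place and add $N$ to the positions of its particles. Since $f_{ab}(x)=f_{ab}(N-x)$, only signs change. There is one sign change for each pair on neighboring levels that has exactly one member in this string. A head has $m$ particles on its neighboring level, and any other particle has $2m$. So the integral is multiplied by $(-1)^m$ if the string has a head, and it is unchanged if the string is a single particle of level $0<a<N$.

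\paragraph{Invariance.}
Take $I$ and $J$ such that one particle of level $a$ is missing. Add it as a separate string with position $\xi$. By cyclicity, the integral is the same whether this string stands first or last. Between two consecutive strings its contour may be moved from the line of one to the line of the other. Hence the sum over $n$ of the differences
\[
(\xi\text{ just after }B_n)-(\xi\text{ just before }B_n),\qquad \xi\text{ on the line of }B_n,
\]
is zero. We compute these differences from \eqref{W}.

If $B_n$ contains none of the levels $a$, $a\pm1$, the difference vanishes. If $B_n=\{0,\dots,a-1\}$, it is the integral with the string $\{0,\dots,a\}$. If $B_n=\{a+1,\dots,N\}$, it is minus the integral with the string $\{a,\dots,N\}$.

Finally, let $B_n$ contain a particle $\xi'$ of level $a$. Write $\psi(x)=(1+1/x)\psi_0(x)$, where $\psi_0$ is even. Let $g(\xi)=(\xi^--\xi)(\xi-\xi^+)$, where $\xi^\pm$ are the positions of the levels $a\pm1$ in $B_n$, and a factor is omitted if that level is absent. Up to a factor symmetric in $\xi$ and $\xi'$, the difference of the integrands is
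\[
g(\xi-\half)-g(\xi+\half)+\frac{g(\xi-\half)+g(\xi+\half)}{\xi-\xi'} .
\]
Since $\deg g\le2$, its symmetrization is $-g'(\xi)-g'(\xi')+2\frac{g(\xi)-g(\xi')}{\xi-\xi'}=0$.

The resulting identity says that $G$ commutes with the action of $E^{a,a+1}$ on $V^{\otimes m}$. Since $G$ also has weight zero, it commutes with $GL(N)$.

\paragraph{Exchange relations.}
We show that
\begin{equation}\label{Gex}
\begin{aligned}
\check R_{j,j+1}(z_j-z_{j+1})\,G(\dots,z_j,z_{j+1},\dots|\bar w)&=G(\dots,z_{j+1},z_j,\dots|\bar w),\\
G(\bar z|\dots,w_j,w_{j+1},\dots)\,\check R_{j,j+1}(w_{j+1}-w_j)&=G(\bar z|\dots,w_{j+1},w_j,\dots).
\end{aligned}
\end{equation}
The $GL(N)$-orbit of a product of two different basis vectors spans $V\otimes V$. So in the first relation it is enough to check the rows with $(i_j,i_{j+1})=(1,2)$. Then the two strings contain only one integration variable $\xi$. Put $x=z_j-z_{j+1}$ and omit the common factors. The required identity is
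\[
\rho(x)f_{00}(x)\bigl[(z_j-\xi-\half)-x(z_{j+1}-\xi+\half)\bigr]=f_{00}(-x)(z_{j+1}-\xi-\half),
\]
and it follows from \eqref{fid}. In the second relation we check the columns with the indices $(N,N-1)$ at the places $j$, $j+1$. With $x=w_{j+1}-w_j$ and the integration variable $\xi+N/2$, the identity is
\[
\rho(x)f_{NN}(x)\bigl[(\xi-w_j-\half)-x(\xi-w_{j+1}+\half)\bigr]=f_{NN}(-x)(\xi-w_{j+1}-\half),
\]
which holds for the same reason. The relations \eqref{Gex} imply (b).

\paragraph{Partial traces.}
Let $i_1=j_1=i$ and $z_1=w_1+\eta$ with a small $\eta>0$. The neighboring strings $B_m$ and $B_{m+1}$ together contain one particle $\xi^a$ of each level $a=0,\dots,N$. Put $x_a=\frac12-\xi^a+\xi^{a-1}$, so that $x_1+\dots+x_N=\eta$. The contours $\re x_a=\eta/N$ are admissible for all $i$. The integrand depends on $i$ only through the linear factor $x_i$. Hence the sum over $i$ has the form
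\[
\eta\int\frac{g(\bar x)}{x_1\cdots x_N}\prod_{a=1}^{N-1}\frac{dx_a}{2\pi i},
\]
where $g$ is holomorphic and decays exponentially near $\re\bar x=0$. Here we have used that $\chi(\frac12-x)$ has a simple pole at $x=0$, with residue $\kappa$. Shift $x_1,\dots,x_{N-1}$ to a fixed small negative real part. This only increases $\re x_N$. As $\eta\to0$, all terms vanish except the full residue, which tends to $g(0)$.

At $\bar x=0$ we have $\xi^a=z_1+a/2$. The factors within the two strings give $\kappa^Nf_{0N}(N/2)$. By \eqref{fid}, the factors that link them with any other particle multiply to a sign. This sign is $+1$ for a head, and $-1$ for each of the $(N-1)(m-1)$ other integration variables. Comparing with the constant in \eqref{G}, we obtain the first formula in (c).

For the second formula let $w_m=z_m+\eta$, and move $B_1$ to the last place. This gives the sign $(-1)^m$. Repeat the argument with $x_a=\frac12+\xi^a-\xi^{a-1}$. The linear factor is now $-x_i$, and each of the $N(m-1)$ other particles of positive level gives $-1$. The total sign is $(-1)^{m+1+N(m-1)}=(-1)^{(N-1)(m-1)}$, as before.

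\paragraph{Analytic continuation.}
Let all $\re z_j$ and $\re w_j$ lie in $(-N/2,N/2)$. Suppose first that $\re z_m\le\dots\le\re z_1$ and $\re w_1\le\dots\le\re w_m$. Place the particle of level $a$ on the line
\[
\re\xi=\Bigl(1-\frac aN\Bigr)\re z_k\quad\text{in }B_{m+1-k},\qquad
\re\xi=\frac N2+\frac aN\re w_k\quad\text{in }B_{m+k}.
\]
Along a string the real part changes by less than $\frac12$ per level. Together with the ordering, this gives admissibility for two strings of the same kind. For neighboring levels in strings of different kinds, $|\re(\xi_q-\xi_p)-N/2|<(N+1)/2$. So these contours are admissible.

Any other point is reached from an ordered one by the relations \eqref{Gex}, using only matrices $\check R(x)$ with $0\le\re x<N$. The matrix $\check R(x)$ is holomorphic for $-1<\re x<N$ and bounded on closed substrips. For each pair of permutations, the resulting expression is holomorphic on a convex tube containing the imaginary points, where all these expressions agree. Hence they define one holomorphic function. Since $G$ is invariant under a common shift of all arguments, $D_m$ is holomorphic in the domain stated in (a). Its boundedness follows from \eqref{crude}.

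Since $\check R(1)$ is proportional to $1-P$, the relations \eqref{Gex} give (d).

\paragraph{The bound \eqref{lower}.}
Let $m=2L$. Let $\bar v$ consist of $L$ zeros followed by $L$ copies of $u$, and let $\bar v'$ be the reversed sequence. By \eqref{Gex}, $D_m(\bar v)=K\,G(\bar v'|\bar v)$, where $K$ is a product of $L^2$ matrices $\check R(u)$. Up to permutations of tensor factors, $K$ is a product of $L$ monodromy matrices of length $L$. Using (c) and \eqref{sharp}, we obtain
\[
1=\tr D_m(\bar v)\le N^{2L}\,\|T_{[1,L]}\|^L\,(CL)^{CL}.
\]
This gives \eqref{lower}. \hfill$\square$

\section{Proof of Lemma~\ref{L-eig}\label{A-eig}}

(a) We use Rogosinski's argument for typically real functions \cite{Rog}. By \eqref{small}, the function $f(u)=-\log(\tau_1(u)/\tau_1(0))$ is holomorphic for $|u|\le u_0$, and $f(u)+f(-u^*)^*$ is uniformly bounded there. So $f$ differs by a bounded function from $g(u)=\frac12(f(u)-f(-u^*)^*)$. We have
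\[
g(u)=-i\sum_{k\ge1}g_k(iu/u_0)^k,\qquad g_k\in\mathbb R,\qquad g_1=u_0E+O(1).
\]
By Lemma~\ref{L-bound}, $\re g\ge-C$ on the right half-circle. Setting $u=-iu_0e^{i\theta}$, we get $C+\sum_kg_k\sin k\theta\ge0$ for $0\le\theta\le\pi$. Multiply this by $k\sin\theta\pm\sin k\theta\ge0$ and integrate. The result is $|g_k|\le k(g_1+C)$. This gives both $E\ge-C$ and \eqref{coef}.

(b) By Lemma~\ref{L-bound} and Montel's theorem, we may assume that all eigenvalues converge inside $\cS$. By (a), the limit of $\tau_1$ is not identically zero. For $N\ge3$, equation \eqref{Tsys} shows that the limits satisfy
\begin{equation}\label{Tlim}
\tau_a(u-\half)\tau_a(u+\half)=\tau_{a+1}(u)\tau_{a-1}(u)
\end{equation}
for $\frac12<\re u<\frac{N-1}2$. By induction on $a$, none of the limits is identically zero.

It follows that the area integrals of $|\log|\tau_a||$ over any compact subset of the \emph{closed} strip are bounded in $L$. Indeed, $\log|\tau_a|$ is bounded above, and it is bounded below at some interior point. Map the strip onto the disc with this point going to the center, and apply the sub-mean value inequality.

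By \eqref{Tsys}, the product $\tau_a(u-\frac12)\tau_a(u+\frac12)$ is uniformly bounded for $u\in\cS$. Hence
\[
\log|\tau_a(u)|\le C+\bigl|\log|\tau_a(u+1)|\bigr|\qquad\text{for }-\half\le\re u\le0,
\]
and similarly with $u-1$ for $\frac N2\le\re u\le\frac{N+1}2$. Thus the subharmonic functions $\log^+|\tau_a|$ are locally bounded in $L^1$ in the wider strip $-\frac12<\re u<\frac{N+1}2$. So they are locally uniformly bounded there. By Vitali's theorem, the convergence extends to the wider strip.

Now \eqref{Tlim} holds throughout the interior of $\cS$, for every $N\ge2$. It continues all the limits meromorphically to $\mathbb C$ in steps of $\frac12$. The product formula in \eqref{prod} follows from \eqref{Tlim} by induction on $a$. Since $\tau_N=1$, it gives $\tau_a(u)\tau_{N-a}(u+N/2)=1$. For imaginary $u$ these two factors are complex conjugate, so both have modulus $1$. \hfill$\square$

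\section{Proof of Lemma~\ref{L-scr}\label{A-scr}}

For imaginary parameters the monodromy matrices are unitary, so the entries of $\bT^0$ are bounded uniformly in the length. Fix a bounded sequence of parameters, lengths $r_n\to\infty$, and a free ultrafilter. All limits below are taken along this ultrafilter, and the $n$th term always uses the $n$th set of parameters. It suffices to show that $\lim\varepsilon_{r_n}=0$.

Let $\mathcal M$ be the set of all numerical matrices
\[
\lim\,\langle\phi_n',\bT^0_{[1,\ell_n]}\phi_n\rangle .
\]
Here $\ell_n\to\infty$ are even, $\phi_n$ and $\phi'_n$ are unit vectors in $V^{\otimes\ell_n}$, and $\langle\phi_n,H_{\ell_n}\phi_n\rangle$ is bounded. Joining two rings into one changes the energy of a tensor product by $O(1)$. Therefore $\mathcal M$ is closed under multiplication.

By \eqref{trT0}, the operator $\tr\bT^0$ has the eigenvalues $|\tau_M|^2-1$. By Lemma~\ref{L-eig}(b), they tend to zero uniformly on eigenvectors of bounded energy. Since $H_\ell\ge-C$, Markov's inequality shows that every element of $\mathcal M$ has zero trace. Thus the linear span of $\mathcal M$ is an algebra in which all powers of all elements are traceless. It consists of nilpotent matrices, so by Engel's theorem it is strictly triangular in some basis. Hence any product of $k=(\dim M)^2$ of its elements is zero.

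Divide $[1,r_n]$ into $k$ consecutive blocks of equal even length $\ell_n$ and a remainder of bounded length. Let $\Pi_K$ be the projector onto the energies at most $K$ of one block, viewed as a ring. If a linear functional $\lambda$ vanishes on $\mathcal M$, then $\lim\|\lambda(\bT^0)\Pi_K\|=0$ by the definition of $\mathcal M$. Therefore, up to an error that tends to zero in norm, the matrix $\bT^0\Pi_K$ of a block belongs to $\mathop{\rm span}\mathcal M\otimes\End V^{\otimes\ell_n}$. Multiplying over the $k$ blocks, we obtain
\[
\lim\,\bigl\|\bT^0_{[1,r_n]}\,\Pi_K^{\otimes k}\bigr\|=0 .
\]
By Lemma~\ref{L-en}, $\|(1-\Pi_K^{\otimes k})\Omega\|^2\le kC/K^2$. Hence $\lim\varepsilon_{r_n}\le C/K$, and it remains to let $K\to\infty$. \hfill$\square$

\end{document}
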